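\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cc}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Bp}{\mathbf B_+}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title{Boundedness of Calabi--Yau threefolds from a single curve}
\author{Claude}
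\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Calabi--Yau threefolds containing one irrational curve of bounded degree, not lying on an exceptional divisor, are bounded up to flops. No fibration is assumed, and the curve may be rigid. The condition is also necessary, and in Picard rank one it gives boundedness up to isomorphism. The main step is an inequality of Hodge index type: unless the threefold is birational to a fibered one, every such curve $C$ and every big divisor $H$ satisfy $(H\cdot C)^3\ge 10^{-90}\vol(H)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties in this paper are complex. A Calabi--Yau threefold is a projective threefold $X$ with $\QQ$-factorial terminal singularities, $K_X\sim0$, and $h^1(\cO_X)=h^2(\cO_X)=0$.

Reid and Yau asked whether these threefolds fall into finitely many families. Most of the progress on this question relies on a fibration. Gross \cite{Gro94} bounded elliptic Calabi--Yau threefolds over rational surfaces up to flops. Filipazzi, Hacon, and Svaldi \cite{FHS} bounded all elliptic Calabi--Yau threefolds up to isomorphism, and Engel, Filipazzi, Greer, Mauri, and Svaldi \cite{EFG} extended this to arbitrary fibrations. For related results in higher dimension, see \cite{FX26,XuF26}.

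Much less is known without a fibration. Picard ranks and Hodge numbers have recently been studied in \cite{XuK26}, but bounds on them do not control the degree of a polarization. The available criteria for boundedness start from information about triple intersections of divisors: either a bound on a volume, as in Matsusaka's theorem and \cite{Bir23}, or the cubic form itself, as in \cite{Wil21,Li26}. In Picard rank one, the number $H^3$ is exactly what one would like to bound.

We show that a single curve can take the place of the fibration. Call a prime divisor $S\subset X$ \emph{exceptional} if $\kappa(X,S)=0$. Such divisors are uniruled, and there are none in Picard rank one. Call an integral curve $C\subset X$ \emph{admissible} if its geometric genus is positive and it lies on no exceptional divisor. For a positive integer $k$, set
\[
\mathfrak F_k\coloneqq\left\{X\ \middle|\ \begin{array}{l}
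\text{$X$ is a Calabi--Yau threefold with a big integral divisor $H$}\\
\text{and an admissible curve $C$ such that $H\cdot C\le k$}
\end{array}\right\}.
\]

\begin{theorem}\label{thm bdd}
The set $\mathfrak F_k$ is bounded up to flops. Conversely, every set of Calabi--Yau threefolds that is bounded up to flops is contained in $\mathfrak F_k$ for some $k$.
\end{theorem}

Nothing is assumed about the singularities, the normal bundle, or the deformations of $C$. In Picard rank one, the statement takes the following form.

\begin{corollary}\label{cor rank one}
Let $X$ be a Calabi--Yau threefold of Picard rank one, and let $H$ be an ample integral divisor. If $X$ contains an irrational curve of degree at most $k$, then $H^3\le10^{90}k^3$. For fixed $k$, these threefolds form a bounded family and have finitely many topological types.
\end{corollary}

This does not settle the question of Reid and Yau, because we do not construct the curve. It shows that, up to flops, their question is equivalent to the existence of one admissible curve of uniformly bounded degree.

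Both statements follow from a numerical criterion for the existence of a fibration. We call $X$ \emph{non-fibered} if no Calabi--Yau threefold birational to $X$ admits a surjective morphism onto a curve or a surface.

\begin{theorem}\label{thm ineq}
Let $X$ be a non-fibered Calabi--Yau threefold, and let $C\subset X$ be an admissible curve. Then every big $\QQ$-divisor $H$ on $X$ satisfies
\[
(H\cdot C)^3\ge10^{-90}\vol(H).
\]
\end{theorem}

The constant has not been optimized. The analogous statement for a K3 surface is classical: the Hodge index theorem gives $(H\cdot C)^2\ge2H^2$ when $C$ has arithmetic genus at least two, while a curve of genus one moves in a pencil. On a threefold, a curve has no self-intersection, and an elliptic curve is often rigid, as the plane cubics on a general quintic are. Theorem~\ref{thm ineq} says that even a rigid elliptic curve forces a fibration once its degree is small compared with the volume.

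None of the three hypotheses in Theorem~\ref{thm ineq} can be removed.

\begin{example}
The threefold has to be non-fibered. Let $X\subset\mathbb P^2\times\mathbb P^2$ be a general hypersurface of bidegree $(3,3)$, and let $C$ be a very general fiber of the first projection. The ample divisors of bidegree $(n,1)$ have degree $3$ on $C$ and unbounded volume.
\end{example}

\begin{example}
The curve has to be irrational. Let $X\subset\mathbb P^3\times\mathbb P^3$ be a general complete intersection of bidegrees $(1,1)$, $(1,1)$, $(2,2)$. Both boundary rays of its movable cone are irrational \cite[\S6]{Ogu14}, so $X$ is non-fibered and has no exceptional divisors. The first projection contracts rational curves, on which the divisors of bidegree $(n,1)$ have constant degree.
\end{example}

\begin{example}
The curve must not lie on an exceptional divisor. Let $X$ be the blow-up of a general quintic with a triple point, with hyperplane class $L$ and exceptional cubic surface $E$. The nef cone is spanned by the big classes $L$ and $L-E$. The movable cone is the union of the nef cone and its image under the covering involution of the degree two map given by $|L-E|$. Hence $X$ is non-fibered. For all $n\ge2$, the ample divisor $nL-E$ has degree $3$ on a plane section of $E$.
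\end{example}

\subsection*{Strategy of proof}
We rescale the polarization to a $\QQ$-divisor $P$ of volume about $1$, and suppose that $a=P\cdot C$ is very small. There are three stages.
\begin{itemize}
\item[(i)] We make $C$ a component of the non-klt locus of a bounded multiple of $P$. A vanishing theorem on that locus forces $C$ to be a smooth elliptic curve with semistable normal bundle. We also show that no effective $D\sim_\QQ P$ has multiplicity greater than $8a^{-1/2}$ along $C$. See \S\ref{sect vanishing} and \S\ref{sect small}.
\item[(ii)] The same vanishing theorem bounds from below the Seshadri constant of $P$ at a very general point; see \S\ref{sect seshadri}. So $|mP|$ has a non-zero Wronskian of order $m/20$. Since $K_X\sim0$, this Wronskian is a section of a multiple of $P$, and (i) bounds its order along $C$.
\item[(iii)] The formal neighborhood of $C$ is the suspension of a formal automorphism of the plane, which preserves area because $K_X\sim0$. It therefore has an approximate first integral; see \S\ref{sect formal}. The level surfaces of this function carry too few sections, so the Wronskian has to vanish along $C$ to a higher order than (ii) allows.
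\end{itemize}

Several ideas come from earlier work. Stage (i) is a variant of subadjunction, and stage (ii) uses the differentiation method of Ein, K\"uchle, and Lazarsfeld \cite{EKL95}. Normalizing the volume, and then playing small Seshadri constants against the absence of fibrations, is also a feature of the recent work on indices in \cite{OAI26,UI26}. The normal form in (iii) follows Arnold \cite{Arn76}, and the first integral is the one familiar from Birkhoff's normal form. The use of the canonical class to construct functions on an infinitesimal neighborhood goes back to Miyaoka \cite{Miy88}. The proof of Theorem~\ref{thm ineq} uses none of the recent preprints mentioned above. Theorem~\ref{thm bdd} relies on \cite{FHS,EFG} for the fibered case.

\section{Preliminaries}

\subsection{Terminology and conventions}
We follow \cite{Laz04} for volumes, Seshadri constants, multiplier ideals, and the augmented base locus $\Bp$.

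A Calabi--Yau threefold $X$ has isolated hypersurface singularities, and every integral Weil divisor on it is Cartier \cite[Lemma 5.1]{Kaw88}. Its Picard group is finitely generated. Hence $X$ has only countably many exceptional divisors, and numerical equivalence agrees with $\QQ$-linear equivalence. A very general point of $X$ lies on no rational curve, so every integral curve through it is admissible.

A set of Calabi--Yau threefolds is \emph{bounded} if its members occur among the fibers of one projective morphism of schemes of finite type. It is \emph{bounded up to flops} if each member is birational to a member of a fixed bounded set of Calabi--Yau threefolds.

\subsection{Base loci and restricted volumes}
We use the following three results.

\begin{theorem}[{\cite[Theorem A]{BBP13}}]\label{thm bbp}
Let $(Y,\Delta)$ be a projective pair with $\Delta\ge0$ and $K_Y+\Delta$ big. Every irreducible component of $\Bp(K_Y+\Delta)$ that is not contained in the non-klt locus of $(Y,\Delta)$ is uniruled.
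\end{theorem}

\begin{theorem}[{\cite{BFJ09}}]\label{thm bfj}
Let $M$ be a big $\QQ$-divisor on a $\QQ$-factorial projective threefold $Y$. Then
\[
\nu_M(G)\coloneqq\frac13\frac{d}{du}\Big|_{u=0}\vol(M+uG)
\]
is a linear function of the numerical class of $G$. For a prime divisor $V$, it equals the restricted volume $\vol_{Y|V}(M)$, which vanishes if $V\subset\Bp(M)$.
\end{theorem}

The singular case follows from the smooth one, since the exceptional divisors of a resolution lie in the augmented base locus of the pull-back of $M$.

\begin{lemma}[{\cite[Proposition 2.3]{EKL95}, \cite[Lemma 1.3]{Nak05}}]\label{lem diff}
Let $P$ be an ample $\QQ$-divisor on a projective variety, and let $x$ be a very general point. Let $\Gamma$ be an integral curve through $x$ with $P\cdot\Gamma<\alpha\mult_x\Gamma$. Then every effective $D\sim_\QQ P$ satisfies $\mult_\Gamma D\ge\mult_xD-\alpha$.
\end{lemma}

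\subsection{Non-fibered Calabi--Yau threefolds}
We call an integral curve \emph{positive} if every big divisor has positive degree on it.

\begin{lemma}\label{lem basic}
Let $X$ be a non-fibered Calabi--Yau threefold, and let $S$ be a prime divisor that is not exceptional.
\begin{enumerate}
\item The divisor $S$ is big, and $|rS|$ has no fixed component for some $r>0$.
\item Every admissible curve is positive, and so is every integral curve through a very general point of $S$.
\item If $P$ is an ample $\QQ$-divisor with $P^3\ge1$, then $uP-S$ is big for all rational $u>3P^2\cdot S$. Moreover, $3(P^2\cdot S)(P\cdot\Gamma)\ge1$ for every positive curve $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Some multiple of $S$ moves, and its fixed part is a multiple of $S$. Removing the fixed part gives $r$. After finitely many flops, $S$ becomes nef, and hence semi-ample by \cite{KMM94}. The associated morphism is not constant and $X$ is non-fibered, so $S$ is big.

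(2) Let $G$ be a big integral divisor. Since $\vol(G+uS)^{1/3}\ge\vol(G)^{1/3}+u\vol(S)^{1/3}$, we have $\nu_G(S)>0$. Thus every divisorial component of $\Bp(G)$ is exceptional. Applying Theorem~\ref{thm bbp} to a klt boundary proportional to $G$, we see that the one-dimensional components are rational curves. So neither kind of curve in the statement lies in $\Bp(G)$, for any of the countably many classes $G$. Finally, $G$ has positive degree on every curve not contained in $\Bp(G)$.

(3) For $m$ large and divisible, choose $m/r$ members of $|rS|$, no two of which have a common component. Vanishing on one of them imposes
\[
h^0(muP)-h^0(muP-rS)=\tfrac12rm^2u^2P^2\cdot S+O(m)
\]
conditions on $H^0(muP)$. Hence $\vol(uP-S)\ge u^3P^3-3u^2P^2\cdot S>0$. For positive $\Gamma$, this gives $uP\cdot\Gamma>S\cdot\Gamma$. The right-hand side is a positive integer, because $S$ is big and Cartier.
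\end{proof}

\subsection{Setup}
Most of the paper is devoted to showing that the following situation cannot occur.

\begin{setup}\label{setup}
Let $X$ be a non-fibered Calabi--Yau threefold, $C\subset X$ an admissible curve, and $P$ an ample $\QQ$-divisor, such that
\[
1<P^3\le2\qquad\text{and}\qquad a\coloneqq P\cdot C\le10^{-30}.
\]
For a divisor $G$, we write $\deg G\coloneqq P^2\cdot G$.
\end{setup}

In this situation, Lemma~\ref{lem basic} gives
\begin{equation}\label{eq large}
\deg S\ge\frac1{3a}\qquad\text{for every non-exceptional prime divisor $S$.}
\end{equation}
An effective $D\sim_\QQ bP$ has degree at most $2b$. Therefore,
\begin{equation}\label{eq coeff}
\text{every non-exceptional component of $D$ has coefficient at most $6ab$.}
\end{equation}
Both statements apply to any prime divisor that contains an admissible curve.

\section{A vanishing theorem along non-klt curves}\label{sect vanishing}

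Nadel vanishing is of little use in Setup~\ref{setup}, since every ample line bundle on $X$ is much larger than $P$. We need a version in which the line bundle is defined only on a curve.

\begin{proposition}\label{prop vanishing}
Let $X$ be a Calabi--Yau threefold, $D$ an effective ample $\QQ$-divisor, and $W\subset X$ a reduced curve. Assume that $\mult_\Gamma D\ge2$ for every component $\Gamma$ of $W$, and that every prime divisor containing such a $\Gamma$ has coefficient less than $1$ in $D$. Let $\eta\colon W'\to W$ be the identity or an \'etale double cover, and let $\cL$ be a line bundle on $W'$ such that $\cL-\eta^*D$ is ample. Then the following hold:
\begin{enumerate}
\item $H^1(W',\cL)=0$; and
\item if $W$ is irreducible with ideal sheaf $I$, and $\mult_WD\ge3$, then
\[
H^1\big(W',\eta^*(I/I^{(2)})\otimes\cL\big)=0,
\]
where $I^{(2)}$ is the symbolic square.
\end{enumerate}
\end{proposition}

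\begin{proof}
For $0\le c\le1$, let $\cJ_c$ be the multiplier ideal of $(X,cD)$, so that $\cJ_0=\cO_X$. Let $Z$ be the subscheme defined by $\cJ_1$. By the assumptions on $D$, each component of $W$ is an irreducible component of $Z$.

\medskip
{\bf Step 1.} {\it We extend $\eta$ and $\cL$ over $Z$.}

The other components of $Z$ meet $W$ in a finite set. By the Mayer--Vietoris sequence, $H^1(Z,\zz/2)\to H^1(W,\zz/2)$ is surjective. So $\eta$ extends to an \'etale cover $\eta\colon Z'\to Z$.

Fix an ample Cartier divisor $A$ on $X$ and an integer $m\gg0$. We can write $\cL\cong\cO_{W'}(m\eta^*A+\sum n_ip_i)$, where the $p_i$ are smooth points of $W'$ that are not embedded points of $Z'$ and lie on no other component of $Z'$. Lifting a uniformizer, we extend each $p_i$ to a Cartier divisor on $Z'$ supported at $p_i$. This extends $\cL$ to a line bundle on $Z'$, which we still call $\cL$. It restricts to $m\eta^*A$ on the components not contained in $W'$. Hence $\cL-c\eta^*D$ is ample on $Z'$ for $0\le c\le1$.

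\medskip
{\bf Step 2.} {\it We prove that $H^1(Z',\eta^*(\cJ_c/\cJ_1)\otimes\cL)=0$ for $0\le c\le1$.}

It is enough to treat the quotient $\cJ_{c-\epsilon}/\cJ_c$ at each jumping number $c\le1$, where $0<\epsilon\ll1$. Let $\mu\colon Y\to X$ be a log resolution, and write $K_Y=\mu^*K_X+\sum k_iE_i$ and $\mu^*D=\sum b_iE_i$. The $k_i$ are non-negative integers. Put $R_c=\sum(k_i-\lfloor cb_i\rfloor)E_i$. Then $\cJ_c=\mu_*\cO_Y(R_c)$, and $R^1\mu_*\cO_Y(R_c)=0$ by local vanishing.

Let $E$ be the sum of those $E_i$ for which $cb_i$ is an integer greater than $k_i$. Then $\mu(E)\subset Z$. The divisors $R_{c-\epsilon}$ and $R_c+E$ differ only along $\mu$-exceptional divisors, and there both have non-negative coefficients. So they have the same direct image, and
\[
\cJ_{c-\epsilon}/\cJ_c=\mu_*\cO_E(R_c+E).
\]
Let $E'=E\times_ZZ'$, with projection $\mu'\colon E'\to Z'$. Let $B'$ be the pull-back to $E'$ of the fractional part $\{c\mu^*D\}$. Then $(E',B')$ is a simple normal crossing pair, and
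\[
(R_c+E)|_{E'}+\mu'^*\cL\sim_\QQ K_{E'}+B'+\mu'^*(\cL-c\eta^*D).
\]
The vanishing theorem of Ambro and Fujino \cite[Theorem 5.6.2]{Fuj17} applies to a line bundle that differs from $K_{E'}+B'$ by the pull-back of an ample $\QQ$-divisor. It states that the direct image of such a line bundle has no higher cohomology. This is the required vanishing.

\medskip
{\bf Step 3.} {\it We conclude.}

For (1), we use the surjection $\cJ_0/\cJ_1\to\cO_W$. For (2), let $c_0$ be the log canonical threshold of $D$ at the generic point of $W$. Then $\cJ_{c_0}\subset I$, with equality at that point, because the multiplier ideal of a log canonical pair is radical. Since $\mult_WD\ge3$, we also have $\cJ_1\subset I^{(2)}$. So there is a map $\cJ_{c_0}/\cJ_1\to I/I^{(2)}$ whose cokernel has finite support.

In both cases, the kernel $\mathcal K$ of the map does not depend on $m$. Twisting by a Cartier divisor with finite support does not change $H^2$. Hence $H^2(Z',\eta^*\mathcal K\otimes\cL)=0$ for $m\gg0$, by Serre vanishing. Both assertions now follow from Step 2.
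\end{proof}

When $W$ is irreducible, we may take $\eta$ to be the identity and $\cL$ to be effective of degree $\lfloor D\cdot W\rfloor+1$. Then $\chi(\cL)=h^0(\cL)\ge1$, and Riemann--Roch gives
\begin{equation}\label{eq genus}
p_a(W)\le\lfloor D\cdot W\rfloor+1.
\end{equation}

\section{Curves of small degree}\label{sect small}

Throughout this section, we work in Setup~\ref{setup}. To apply Proposition~\ref{prop vanishing}, we need a divisor that is singular along $C$. Counting parameters does not provide one, as we know nothing yet about the normal bundle of $C$.

\begin{proposition}\label{prop lower}
There is an effective $D\sim_\QQ P$ with $\mult_CD\ge\frac15$.
\end{proposition}

\begin{proof}
Assume the contrary. By Lemma~\ref{lem basic}(3), every prime divisor $S\supset C$ then satisfies
\begin{equation}\label{eq multC}
\mult_CS\le\tfrac35\deg S.
\end{equation}
Let $x$ be a very general point of $C$. Let $\pi\colon Y\to X$ be the blow-up of $x$, with exceptional divisor $E$. We denote strict transforms by a tilde. The divisor $\pi^*P-E$ is big, because $P^3>1$. Set
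\begin{equation}\label{eq M}
M\coloneqq\pi^*P-\tfrac14E=\tfrac34\pi^*P+\tfrac14(\pi^*P-E).
\end{equation}

\medskip
{\bf Step 1.} {\it We find a prime divisor $S\supset C$ with $\widetilde S\subset\Bp(M)$.}

Choose an effective $\Delta\sim_\QQ4\pi^*P-3E$, so that $K_Y+\Delta\sim_\QQ4M$. By our assumption, $\Delta$ has multiplicity less than $\frac45$ along $\widetilde C$. So $(Y,\Delta)$ is klt at the generic point of $\widetilde C$. Since $M\cdot\widetilde C=a-\frac14<0$, the curve $\widetilde C$ lies on a component of $\Bp(M)$. This component is uniruled by Theorem~\ref{thm bbp}. As $C$ is irrational, it must be a surface $\widetilde S$.

\medskip
{\bf Step 2.} {\it Let $n=\mult_xS$. We show that $n>\mult_CS$, and that $S$ is the only member of $|S|$ with multiplicity at least $n-1$ at $x$.}

We have $\nu_M(\widetilde S)=0$ and $\nu_M(E)\le\vol(M|_E)=\frac1{16}$. By \eqref{eq M}, all but finitely many prime divisors $V\subset Y$ satisfy
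\[
\nu_M(V)=\vol_{Y|V}(M)\ge\tfrac9{16}(\pi^*P)^2\cdot V.
\]
Suppose that a multiple of $\pi^*S-jE=\widetilde S+(n-j)E$ moves without fixed components. Applying the last inequality to the components of a general member, we get
\begin{equation}\label{eq mobile}
n-j\ge9\deg S.
\end{equation}
By Lemma~\ref{lem basic}(1), there is such a rational number $j\ge0$. Hence $n\ge9\deg S>\mult_CS$, by \eqref{eq multC}.

If a second member of $|S|$ had multiplicity at least $n-1$ at $x$, it would span with $S$ a pencil without fixed components. Then \eqref{eq mobile} would hold for some $j\ge n-1$, contradicting \eqref{eq large}.

\medskip
{\bf Step 3.} {\it We move $x$ along $C$.}

Fix a line bundle on $X$ and an integer. For $y$ in a dense open subset of $C$, the sections vanishing to at least that order at $y$ form a vector bundle. When this bundle has rank one, it defines a map from the open subset to the linear system. The map is either constant, or has non-zero differential outside a finite set. There are countably many choices of line bundle and integer, so the very general point $x$ avoids all the finite sets excluded here.

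Apply this to $\cO_X(S)$ and $n$. By Step 2, the rank is one and the map is not constant. Let $\sigma(y)$ be a local generator of the rank one bundle. Its derivative with respect to $y$ at $y=x$ is a section of $\cO_X(S)$. This section vanishes to order at least $n-1$ at $x$ and is not proportional to $\sigma(x)$. This contradicts Step 2.
\end{proof}

\begin{corollary}\label{cor shape}
The curve $C$ is a smooth elliptic curve contained in the smooth locus of $X$. Its normal bundle is semistable and has trivial determinant.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop lower}, there is an effective $D\sim_\QQ15P$ with $\mult_CD\ge3$. By \eqref{eq coeff}, Proposition~\ref{prop vanishing} applies to $D$ and $W=C$. Since $D\cdot C=15a<\frac12$, inequality \eqref{eq genus} gives $p_a(C)\le1$. The geometric genus of $C$ is positive, so $C$ is smooth of genus one.

Let $I$ be the ideal sheaf of $C$. The sheaf $\cN=I/I^{(2)}$ is a vector bundle of rank two on $C$. Exterior differentiation gives a map
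\[
\det\cN\otimes\omega_C\longrightarrow\omega_X|_C,
\]
cf.\ \cite[\S2]{Mor88}, which is an isomorphism at the smooth points of $X$. It vanishes at the singular points, since on a hypersurface the image of $\bigwedge^3\Omega_X\to\omega_X$ is given by the Jacobian ideal. Therefore $\deg\cN\le0$. If equality holds, then $X$ is smooth along $C$ and $\det\cN$ is trivial.

Let $\eta\colon C'\to C$ be a connected \'etale double cover. By Proposition~\ref{prop vanishing}(2), we have $H^1(C',\eta^*\cN\otimes\cL)=0$ for every $\cL$ of degree one. It follows that $\eta^*\cN$ has no quotient line bundle of negative degree. Since its degree is even and non-positive, it is semistable. By \cite{Ati57}, it is then an extension of two line bundles of the same degree, and this degree must be zero. Hence $\cN$ is semistable of degree zero.
\end{proof}

We now bound multiplicities along $C$ from above. The exponent $-\frac12$ will be important.

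\begin{proposition}\label{prop upper}
Every effective $D\sim_\QQ P$ satisfies $\mult_CD\le8a^{-1/2}$.
\end{proposition}

\begin{proof}
Let $S\supset C$ be a prime divisor, and set $n=\mult_CS$ and $d=\deg S$. Since $\deg D\le2$, it suffices to show that $n\le4a^{-1/2}d$.

Let $S'\to S$ be a resolution. Let $A$ be a general member of a very ample system $|rP|$. On the smooth surface $A$, the curve $S\cap A$ has $ra$ points of multiplicity $n$. Its normalization is the preimage $\Gamma'$ of $A$ in $S'$. Comparing the genus formulas on $A$ and on $S'$, and then using the Hodge index theorem, we obtain
\begin{equation}\label{eq conductor}
K_{S'}\cdot P\le S^2\cdot P-n(n-1)a\le d^2-n(n-1)a.
\end{equation}

We claim that $-K_{S'}\cdot P\le12d^2$. We may assume that $K_{S'}\cdot P<0$. By bend and break \cite[Theorem 5]{MM86}, a very general point of $S'$ lies on a rational curve $\ell$ with
\[
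P\cdot\ell\le4\,\frac{P\cdot\Gamma'}{-K_{S'}\cdot\Gamma'}=\frac{4d}{-K_{S'}\cdot P}.
\]
By Lemma~\ref{lem basic}, the image of $\ell$ in $X$ is positive, and so $P\cdot\ell\ge1/(3d)$. This proves the claim.

Now \eqref{eq conductor} gives $n(n-1)a\le13d^2$. Since $1\le3ad$ by \eqref{eq large}, we conclude that
\[
n\le1+\sqrt{13}\,a^{-1/2}d\le4a^{-1/2}d.\qedhere
\]
\end{proof}

\section{Seshadri constants at a very general point}\label{sect seshadri}

\begin{proposition}\label{prop seshadri}
In Setup~\ref{setup}, the Seshadri constant of $P$ at a very general point of $X$ is at least $\frac1{10}$.
\end{proposition}

\begin{proof}
Let $x$ be very general. Call an integral curve $\Gamma$ through $x$ \emph{short} if $P\cdot\Gamma<\frac1{10}\mult_x\Gamma$, and suppose that a short curve exists. Choose an effective $D\sim_\QQ3P$ with $\mult_xD\ge3$. By Lemma~\ref{lem diff}, we have $\mult_\Gamma D>2$ for every short $\Gamma$. By \eqref{eq coeff}, Proposition~\ref{prop vanishing} applies to $D$ and any finite union of short curves.

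\medskip
{\bf Step 1.} {\it A short curve is smooth and elliptic.}

Let $n=\mult_x\Gamma$. Since $\Gamma$ is irrational, we have $p_a(\Gamma)\ge n$. By \eqref{eq genus},
\[
n\le p_a(\Gamma)\le3P\cdot\Gamma+1<\tfrac3{10}n+1.
\]
Hence $n=p_a(\Gamma)=1$, the curve $\Gamma$ is smooth, and $P\cdot\Gamma<\frac1{10}$.

\medskip
{\bf Step 2.} {\it There is only one short curve.}

Suppose that there are two, and let $W$ be their union. Let $l\ge1$ be the length of their intersection. If a line bundle $\cL$ on $W$ has degree one on each component, then $\chi(\cL)=2-l$, and $H^1(W,\cL)=0$ by Proposition~\ref{prop vanishing}(1). If $l\ge2$, this fails for an effective $\cL$. If $l=1$, then $W$ is nodal, and it fails for $\cL=\omega_W$.

\medskip
{\bf Step 3.} {\it We reach a contradiction.}

A very general point of $X$ lies on exactly one smooth elliptic curve of degree less than $\frac1{10}$. So there is a smooth proper family $\mathcal C\to B$ of such curves over a smooth quasi-projective surface, such that the evaluation map $e\colon\mathcal C\to X$ is birational. As $X$ is terminal, $K_{\mathcal C}$ is linearly equivalent to an effective divisor containing every $e$-exceptional divisor. It has degree zero on the fibers. After shrinking $B$, we may therefore assume that $e$ contracts no divisor.

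Take an integral curve $B_1\subset B$ through a very general point, and let $S$ be the closure of $e(\mathcal C\times_BB_1)$. Then $e^*S$ is vertical over $B$, so $S$ has degree zero on the curves of the family. On the other hand, $S$ is not exceptional, and a very general curve of the family is admissible. This contradicts Lemma~\ref{lem basic}.
\end{proof}

\section{The formal neighborhood of an elliptic curve}\label{sect formal}

In this section, $C$ is a smooth elliptic curve in a smooth threefold with trivial canonical bundle, and its normal bundle is semistable. We write $w=(x,y)$ for a pair of formal variables, and $\fm$ for the ideal that they generate.

A uniformization $C=\cc^*/q^\zz$ induces a covering of each infinitesimal neighborhood of $C$. We denote by $\varphi$ the deck transformation that lifts multiplication by $q$.

\begin{proposition}\label{prop normal form}
For a suitable uniformization, the covering of the formal neighborhood of $C$ is isomorphic to $(\cc^*,\cO_{\cc^*}[[x,y]])$, in such a way that
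\[
\varphi(z,w)=(Q(w)z,\,g(w)).
\]
Here $Q\in\cc[[x,y]]$ satisfies $Q(0)=q$, and $g$ is a formal automorphism of $(\cc^2,0)$ that preserves a non-degenerate formal $2$-form.
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it We choose the uniformization.}

The conormal bundle has trivial determinant. By \cite{Ati57}, it is either $L\oplus L^{-1}$ with $\deg L=0$, or the non-split extension of $L$ by itself with $L^2$ trivial. For any uniformization, $L$ is given by a constant factor of automorphy $\lambda$. The conormal bundle is then given by a constant matrix $A\in\mathrm{SL}_2(\cc)$ with eigenvalues $\lambda^{\pm1}$. We may arrange that
\begin{equation}\label{eq resonance}
q^j\ne\lambda^k\qquad\text{for all $j,k\in\zz$ with $j\ne0$.}
\end{equation}
Indeed, this is automatic if $L$ is not torsion. If $L$ is torsion, it is given by a character of finite order of the period lattice. The kernel of this character contains a primitive vector. Using that vector to define $\cc^*$, we may take $\lambda$ to be a root of unity.

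\medskip
{\bf Step 2.} {\it We remove the dependence on $z$.}

Since $\cc^*$ is Stein, the coordinate $z$ and a flat frame $x,y$ of the conormal bundle lift compatibly to all infinitesimal neighborhoods. This identifies the covering with $(\cc^*,\cO_{\cc^*}[[x,y]])$. We have $\varphi^*z\equiv qz$ modulo $\fm$, and $\varphi^*w\equiv Aw$ modulo $\fm^2$.

Suppose inductively that, for some $n\ge1$,
\[
\varphi^*z\equiv z\big(Q(w)+u(z,w)\big)\bmod\fm^{n+1},\qquad
\varphi^*w\equiv g(w)+v(z,w)\bmod\fm^{n+2},
\]
where $u$ and $v$ are homogeneous in $w$ of degrees $n$ and $n+1$. Replace $z$ by $z(1+\alpha)$ and $w$ by $w+\beta$, where $\alpha$ and $\beta$ are also homogeneous of degrees $n$ and $n+1$. This adds to $u$ and $v$ the terms
\[
q\big(\alpha(qz,Aw)-\alpha(z,w)\big)\qquad\text{and}\qquad\beta(qz,Aw)-A\beta(z,w).
\]
On the Laurent coefficients of $z^j$, these two operators have eigenvalues of the form $q(q^j\lambda^k-1)$ and $q^j\lambda^k-\lambda^{\pm1}$. By \eqref{eq resonance}, they are invertible for $j\ne0$. The inverses are bounded independently of $j$, since $|q|\ne1$. So we can choose $\alpha$ and $\beta$, holomorphic in $z\in\cc^*$, that make $u$ and $v$ independent of $z$. The successive changes of coordinates converge $\fm$-adically and give the stated form of $\varphi$.

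\medskip
{\bf Step 3.} {\it We find the invariant form.}

A nowhere vanishing $3$-form on the threefold pulls back to $\rho(z,w)\frac{dz}z\wedge dx\wedge dy$. Its invariance under $\varphi$ means that
\[
\rho\big(Q(w)z,g(w)\big)\,\mathrm{Jac}(g)=\rho(z,w).
\]
Let $\rho_0(w)$ be the coefficient of $z^0$ in $\rho$. Comparing the coefficients of $z^0$ shows that $g$ preserves $\rho_0\,dx\wedge dy$. Since $\det A=1$, the function $\rho(z,0)$ descends to $C$. It is therefore a non-zero constant, and $\rho_0(0)\ne0$.
\end{proof}

An area preserving formal automorphism always has a non-constant invariant function, but its order may be arbitrarily large. We can bound the order if we ask only for approximate invariance.

\begin{lemma}\label{lem first integral}
Let $g$ be a formal automorphism of $(\cc^2,0)$ preserving a non-degenerate formal $2$-form $\omega$, and let $R\ge2$ be an integer. Then there is $f\in\cc[[x,y]]$ of order $e$ such that
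\[
1\le e\le2R\qquad\text{and}\qquad g^*f-f\in\fm^{Re}.
\]
\end{lemma}

\begin{proof}
The formal automorphisms preserving $\omega$ form an inverse limit of linear algebraic groups. Let $g=g_s\exp(\xi)$ be the Jordan decomposition in this group. The formal vector field $\xi$ preserves $\omega$ and is invariant under $g$. Hence $\iota_\xi\omega=dh$ for a unique $h\in\fm$, and $g^*h=h$. If $\ord h\le2R$, we take $f=h$.

Otherwise, the coefficients of $\xi$ lie in $\fm^{2R}$. The semisimple part $g_s$ is linear and diagonal in suitable formal coordinates $x',y'$, and it has determinant $1$. Thus it fixes $f=x'y'$. This function has order $2$, and $g^*f-f\in\fm^{2R}$.
\end{proof}

\section{Proof of the main results}

\begin{proposition}\label{prop main}
There is no triple $(X,C,P)$ as in Setup~\ref{setup}.
\end{proposition}

\begin{proof}
Suppose that there is one, and set
\[
T=\lceil8a^{-1/2}\rceil,\qquad R=10^8.
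\]
Then $aT^2\le81$ and $T\ge8\cdot10^{15}$. By Corollary~\ref{cor shape}, the results of \S\ref{sect formal} apply to $C$. Fix coordinates $(z,x,y)$ as in Proposition~\ref{prop normal form}, and a function $f$ of order $e$ as in Lemma~\ref{lem first integral}. Put $r=Re$, so that $r\le2R^2\le20T$.

Let $m$ be large and divisible. Set
\[
L=\cO_X(mP),\qquad V=H^0(X,L),\qquad s=\frac m{20},\qquad n_s=\binom{s+3}3.
\]
We will estimate in two ways the space of $s$-jets of sections of $L$ along an arc transverse to $C$.

\medskip
{\bf Step 1.} {\it The Wronskian gives a lower bound.}

On the smooth locus of $X$, the bundle $J^s(L)$ of $s$-jets has rank $n_s$. Its determinant is $L^{\otimes n_s}$, because $K_X\sim0$. By Proposition~\ref{prop seshadri} and \cite[Theorem 5.1.17]{Laz04}, the space $V$ generates $J^s(L)$ at a general point. So the wedge product of the jets of $n_s$ suitable sections is a non-zero section $\mathrm{Wr}$ of $L^{\otimes n_s}$. It extends over $X$ by normality, and Proposition~\ref{prop upper} gives
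\[
\ord_C\mathrm{Wr}\le n_smT.
\]
For general $z_0\in\cc^*$ and $(x_0,y_0)\in\cc^2$, the formal arc $\gamma(t)=(z_0,tx_0,ty_0)$ satisfies $\ord_t\gamma^*\mathrm{Wr}=\ord_C\mathrm{Wr}$.

The module $\gamma^*J^s(L)$ is free of rank $n_s$ over $\cc[[t]]$. By the above, the cokernel of $V\otimes\cc[[t]]\to\gamma^*J^s(L)$ has length at most $n_smT$. Therefore, the image $U$ of the map
\begin{equation}\label{eq eval}
V\otimes\cc[t]\longrightarrow\gamma^*J^s(L)\big/t^{2mT}\gamma^*J^s(L)
\end{equation}
satisfies
\begin{equation}\label{eq lower}
\dim_\cc U\ge2n_smT-n_smT=n_smT.
\end{equation}

\medskip
{\bf Step 2.} {\it We thicken the level surface of $f$ through $\gamma$.}

Let $\Lambda=\cc[[x,y,t]]$, with maximal ideal $\fn$, and let $g$ act on $\Lambda$ fixing $t$. Set
\[
F=f(x,y)-f(tx_0,ty_0),\qquad N=3mT,\qquad\fa=\sum_{i\ge0}F^i\,\fn^{N-ir},
\]
where $\fn^j=\Lambda$ for $j\le0$. Since $g^*F-F\in\fn^r$, the ideal $\fa$ is invariant under $g$.

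We estimate its colength by filtering $\Lambda/\fa$ by the powers of $F$. There are at most $N/r+1$ non-zero steps, and each is a quotient of $\Lambda/((F)+\fn^N)$. Since $F$ has order $e$, this last ring has dimension at most $eN(N+1)/2$. As $e/r=1/R$, we get
\begin{equation}\label{eq colength}
\dim_\cc\Lambda/\fa\le\frac{N^3}{2R}+O(m^2).
\end{equation}

By invariance, $\fa$ descends to an ideal on an infinitesimal neighborhood of $C\times\{0\}$ in $X\times\mathbb A^1$, where $t$ is the coordinate on $\mathbb A^1$. By GAGA, it defines a closed subscheme $Z\subset X\times\mathbb A^1$ supported on $C\times\{0\}$. The graded pieces of the $\fn$-adic filtration of $\cO_Z$ are vector bundles on $C$ with constant factors of automorphy. Each of them is therefore an iterated extension of line bundles of degree zero. Since $\deg L|_C=ma>0$, it follows that
\begin{equation}\label{eq sections}
h^0(Z,L)\le ma\cdot\dim_\cc\Lambda/\fa.
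\end{equation}

\medskip
{\bf Step 3.} {\it The map \eqref{eq eval} factors through $H^0(Z,L)$.}

The completed local ring of $X\times\mathbb A^1$ at $(\gamma(0),0)$ is $\widehat\cO=\cc[[z-z_0,x,y,t]]$. In it, the graph of $\gamma$ has ideal
\[
\mathfrak p=(z-z_0,\ x-tx_0,\ y-ty_0).
\]
After trivializing $L$, the target of \eqref{eq eval} is $\widehat\cO/(\mathfrak p^{s+1}+(t^{2mT}))$. So it is enough to check that $\fa\subset\mathfrak p^{s+1}+(t^{2mT})$.

We have $F\in\mathfrak p$ and $\fn\subset\mathfrak p+(t)$. The terms of $\fa$ with $i>s$ lie in $\mathfrak p^{s+1}$. For $i\le s$, we have
\[
F^i\fn^{N-ir}\subset\sum_{j=0}^{N-ir}t^{N-ir-j}\,\mathfrak p^{i+j}.
\]
If $i+j\le s$, then the exponent of $t$ is at least $N-rs=3mT-rm/20\ge2mT$. This proves the inclusion.

\medskip
{\bf Step 4.} {\it We compare the two bounds.}

By Step 3, we have $\dim_\cc U\le h^0(Z,L)$. Combining \eqref{eq lower}, \eqref{eq colength}, and \eqref{eq sections}, we find
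\[
\frac{m^3}{6\cdot20^3}\cdot mT\le ma\cdot\frac{27m^3T^3}{2R}+O(m^3).
\]
Letting $m\to\infty$ gives
\[
R\le648000\,aT^2\le648000\cdot81<10^8,
\]
which contradicts the choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm ineq}]
Assume first that $H$ is ample. If $(H\cdot C)^3<10^{-90}H^3$, then a suitable rational multiple $P$ of $H$ is as in Setup~\ref{setup}. This is impossible by Proposition~\ref{prop main}. By continuity, the inequality also holds for nef $H$.

Now let $H$ be big. Write $H=M+G$, where $M$ is movable, $\vol(M)=\vol(H)$, and $G\ge0$ is supported in $\Bp(H)$. As we saw in the proof of Lemma~\ref{lem basic}, the curve $C$ lies in the augmented base locus of no big divisor. In particular, $G\cdot C\ge0$.

An $M$-MMP consists of flops and ends with a Calabi--Yau threefold $X'$ on which the strict transform $M'$ is nef. It is an isomorphism outside $\Bp(M)$. So $C$ has a strict transform $C'$, which is admissible, and $M\cdot C\ge M'\cdot C'$ by the negativity lemma. Since $X'$ is non-fibered, we conclude that
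\[
(H\cdot C)^3\ge(M'\cdot C')^3\ge10^{-90}(M')^3=10^{-90}\vol(H).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm bdd}]
Fibered Calabi--Yau threefolds are bounded, by \cite[Theorem 1.1]{FHS} and \cite[Corollary 1.2]{EFG}. So we only need to consider non-fibered $X\in\mathfrak F_k$. Let $H$ and $C$ be as in the definition of $\mathfrak F_k$. By Theorem~\ref{thm ineq}, we have $\vol(H)\le10^{90}k^3$.

By \cite[Corollary 1.4]{Bir23}, there is a universal integer $b$ such that $|bH|$ defines a birational map. Its mobile part is an integral divisor, which becomes nef and big on a Calabi--Yau threefold $X'$ birational to $X$. Its volume is at most $10^{90}b^3k^3$. Calabi--Yau threefolds with a nef and big integral divisor of bounded volume form a bounded family \cite[Corollary 1.6]{Bir23}. This proves the first assertion.

Conversely, suppose that $X$ is birational to a Calabi--Yau threefold $X'$ with a very ample divisor $H'$ such that $(H')^3\le k$. The intersection of two very general members of $|H'|$ is an admissible curve of degree at most $k$. The map $X'\dashrightarrow X$ is an isomorphism in codimension one, so it is an isomorphism near this curve. Taking strict transforms, we get $X\in\mathfrak F_k$.
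\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor rank one}]
Every prime divisor on $X$ is ample. Hence $X$ is non-fibered, and every irrational curve on it is admissible. Theorem~\ref{thm ineq} gives the bound on $H^3$. Boundedness follows from \cite[Corollary 1.6]{Bir23}, and the finiteness of topological types from \cite[Corollaire 5.1]{Ver76}.
\end{proof}

\end{document}
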